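\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Subsection}[1]{\subsection{#1} ${}^{}$}

\def\C{{\mathbb C}}
\def\N{{\mathbb N}}
\def\R{{\mathbb R}}
\def\S{{\mathbb S}}
\def\CB{{\mathcal B}}
\def\CD{{\mathcal D}}
\def\CE{{\mathcal E}}
\def\CI{{\mathcal I}}
\def\CO{{\mathcal O}}
\def\CV{{\mathcal V}}
\def\<{\langle}
\def\>{\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ind}{ind}

\title[Resonances determine the De Sitter--Schwarzschild metric]{The De Sitter--Schwarzschild metric is determined by its resonances}
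\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the De Sitter--Schwarzschild black hole is determined by its resonances among all static space-times which agree with it near the horizons. No symmetry, smallness, topological condition or field equation is imposed, and finitely many resonances may be ignored. The result is unconditional for the Klein--Gordon equation with the conformal mass. It holds for the massless wave equation if the total energy of the perturbation is non-negative. The proof combines a sum rule for the resonances with a sharp inequality: for given surface gravities, De Sitter--Schwarzschild is, up to conformal changes, the only static minimizer of the $L^2$ norm of the Weyl tensor.
\end{abstract}

\maketitle

\section{Introduction}

The direct theory of black hole resonances is by now well developed. For the De Sitter--Schwarzschild metric, S\'a Barreto and Zworski \cite{SZ} located the resonances in strips, and Bony and H\"afner \cite{BH} expanded the waves in terms of them. Rotating black holes were treated by Dyatlov \cite{Dy} and Vasy \cite{Va}, and this line of work led to the nonlinear stability theorem of Hintz--Vasy \cite{HV}. We refer to Hintz \cite{Hi} for mode stability in the full subextremal range, and to J\'ez\'equel \cite{Je}, Hitrik--Zworski \cite{HZ} and Stucker \cite{St} for the number of resonances.

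One of the motivations given in \cite{BH} is that resonances can be measured, and so reveal the presence of a black hole. This presupposes the answer to an inverse problem: can a different space-time ring at the same frequencies? Uhlmann--Wang \cite{UW} and Li \cite{Li} recover the parameters of a black hole from its resonances, and Daud\'e--Nicoleau \cite{DN} recover them from the scattering matrix. In these works the metric is known in advance to belong to a finite dimensional family. To our knowledge, no black hole has been shown to be determined by its resonances in an infinite dimensional class of metrics without symmetry. The aim of this paper is to prove such a result.

In Euclidean scattering there are a few theorems of this kind for compactly supported perturbations. S\'a Barreto--Tang \cite{ST} showed that non-flat metric perturbations of $\R^3$ create resonances, and Hassell--Zworski \cite{HaZ} showed that the ball is determined by its resonances among obstacles. See also Borthwick--Perry \cite{BP} for manifolds which are hyperbolic near infinity. The common idea, which we follow, is that the resonances determine most of the heat invariants. One then needs a geometric inequality whose equality case singles out the model. For a black hole the model is not homogeneous, and finding this inequality is the main difficulty.

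The relevant heat invariant turns out to contain the $L^2$ norm of the Weyl tensor. We prove that, among all static black holes with two spherical horizons of given surface gravities, this norm is smallest for De Sitter--Schwarzschild. Together with a sum rule, this shows that every localized static deformation of the black hole, however small and however far from the photon sphere, moves infinitely many resonances of the field with the conformal mass.

Our method has limits. We do not treat rotation, nor deformations which reach the horizons. As in \cite{BH}, we need the resolvent to be meromorphic at the origin, which excludes the Schwarzschild metric. For the massless field we need an energy condition, and we do not know whether it can be removed.

By a \emph{static black hole} we mean a space-time
\begin{equation}\label{static}
\R_t\times X,\qquad g=N^2dt^2-\gamma ,
\end{equation}
where $X$ is the interior of a compact connected $3$-manifold with boundary, $\gamma$ is a Riemannian metric and $N>0$ on $X$. The boundary components are the horizons. Near each of them we require, in Gaussian coordinates $(\rho,\omega)$, that $\gamma=d\rho^2+\gamma_\rho$, that $\gamma_\rho$ and $N/\rho$ be smooth functions of $(\rho^2,\omega)$, and that $N/\rho$ be equal to a constant $\kappa>0$ at $\rho=0$. This is the usual regularity of a non-degenerate horizon, and $\kappa$ is its surface gravity. We set
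\[
h=N^{-2}\gamma,\qquad E=\Ric_h-\tfrac13\Scal_h h,\qquad S=\Scal_\gamma-2N^{-1}\Delta_\gamma N .
\]
Thus $h$ is the optical metric, $E$ is its trace-free Ricci tensor, and $S$ is the scalar curvature of the Riemannian metric $N^2dt^2+\gamma$. The Weyl tensor of the latter satisfies
\begin{equation}\label{weyl}
|{\rm Weyl}|^2\,N\,dv_\gamma=2|E|_h^2\,dv_h .
\end{equation}
This follows from conformal invariance and a computation for the product $dt^2+h$.

The De Sitter--Schwarzschild black hole, whose attributes carry the index $\star$, is given by
\begin{gather*}
X_\star=\,]r_-,r_+[\,\times\S^2,\qquad N_\star=\alpha,\qquad \gamma_\star=\alpha^{-2}dr^2+r^2|d\omega|^2,\\
\alpha^2=1-\frac{2M}{r}-\frac{\Lambda r^2}{3},\qquad M>0,\quad 0<9M^2\Lambda<1 .
\end{gather*}
Here $r_\pm$ are the positive zeros of $\alpha^2$. The surface gravities are $\kappa_\pm=\frac12|\partial_r\alpha^2(r_\pm)|$, and $S_\star=4\Lambda$. We say that \eqref{static} is a \emph{localized perturbation} of $g_\star$ if, outside compact sets, $(X,\gamma,N)$ coincides with $(X_\star,\gamma_\star,N_\star)$. The topology of $X$ is arbitrary. The total energy of the perturbation is
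\[
\CE=\frac1{16\pi}\int_X(\Scal_\gamma-2\Lambda)\,N\,dv_\gamma .
\]
If $g$ is regarded as a solution of the Einstein equations with cosmological constant $\Lambda$ and some matter, then $(\Scal_\gamma-2\Lambda)/16\pi$ is the energy density of this matter. So the weak energy condition implies $\CE\geq0$.

Fix a mass $\mu\geq0$ and a real function $U\in C^\infty(X)$ equal to $\mu^2$ outside a compact set. For $\varphi=Nu$, the equation $(\Box_g+U)u=0$ becomes $\partial_t^2\varphi+P\varphi=0$, where
\begin{equation}\label{P}
P=-\Delta_h+\tfrac16\Scal_h+\CV,\qquad \CV=N^2\big(U-\tfrac16S\big).
\end{equation}
The operator $P$ is selfadjoint on $L^2(X,dv_h)$, and it is non-negative if $U\geq0$. We write $P_\star$ for the operator associated with $g_\star$ and $U=\mu^2$. For $\mu=0$ it is unitarily equivalent to the operator of \cite{BH}. For the \emph{conformal mass} $\mu^2=2\Lambda/3$ we have $\CV_\star=0$.

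The resolvent $(P-\lambda^2)^{-1}:L^2_{\rm comp}\to L^2_{\rm loc}$ continues meromorphically from $\im\lambda\gg1$ to $\C$ (see Section \ref{s:red}). Its poles are the resonances. The multiplicity $m(\lambda)$ is the rank of the residue at $\lambda$, and $m(\lambda)=0$ if $\lambda$ is not a pole. Our main result is the following.

\begin{theorem}\sl\label{main}
Let $g$ be a localized perturbation of $g_\star$. Assume that $P$ has no resonance in $\im\lambda>0$, which is automatic if $U\geq0$, and that $m(\lambda)=m_\star(\lambda)$ for all but finitely many $\lambda\in\C$.

$(i)$ Let $\mu^2=2\Lambda/3$. Then $U=S/6$ and $g$ is conformal to $g_\star$. If $U$ is constant, then $g$ is isometric to $g_\star$.

$(ii)$ Let $U=0$ and $\CE\geq0$. Then $g$ is isometric to $g_\star$.
\end{theorem}

\begin{remark}\rm
a) Part $(i)$ covers both the Klein--Gordon operator $\Box_g+2\Lambda/3$ and the conformal wave operator $\Box_g+S/6$. For the second one, the conformal class is all that the resonances can determine.

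b) If $m=m_\star$ everywhere, the assumption on $\im\lambda>0$ holds for every $U$, since $P_\star\geq0$.

c) The proof also shows that $g$ is isometric to $g_\star$, with no energy condition, as soon as $\Box_g+\mu^2$ and $\Box_{g_\star}+\mu^2$ have the same resonances for any three distinct masses.
\end{remark}

Theorem \ref{main} rests on two results of independent interest. The first one is a sum rule. Put
\begin{equation}\label{I}
\CI=\int_X\Big(\frac1{60}|E|^2+\frac12\CV^2\Big)dv_h .
\end{equation}
This integral converges, because $|E|_h$ and $\CV$ are $\CO(N^2)$ and $dv_h=N^{-3}dv_\gamma$.

\begin{theorem}\sl\label{sum}
Let $g$ be a localized perturbation of $g_\star$. The number of resonances of $P$ in $|\lambda|\leq r$ grows at most polynomially in $r$. For every large integer $n$ there are constants $c_j$ such that, as $s\to+\infty$,
\begin{equation}\label{sumrule}
\sum_{\lambda\in\C}\frac{m(\lambda)-m_\star(\lambda)}{(s+i\lambda)^n}\sim\frac{n}{8\pi}\,\frac{\CI-\CI_\star}{s^{n+1}}+\sum_{j\geq1}\frac{c_j}{s^{n+1+2j}} .
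\end{equation}
\end{theorem}

The second one is the geometric inequality. It does not require $g$ to agree with $g_\star$ anywhere.

\begin{theorem}\sl\label{ineq}
Consider a static black hole whose boundary consists of two spheres, with surface gravities $\kappa_-$ and $\kappa_+$. Then
\begin{equation}\label{W}
\int_X|E|^2dv_h\geq\int_{X_\star}|E_\star|^2dv_{h_\star}=16\pi M\big(r_-^{-2}-r_+^{-2}\big).
\end{equation}
Equality holds if and only if $(X,h)$ is isometric to $(X_\star,h_\star)$.
\end{theorem}

\begin{remark}\rm
a) For the conformal mass, the leading coefficient in \eqref{sumrule} is therefore non-negative. It vanishes only if $h$ is isometric to $h_\star$ and $\CV=0$.

b) Kobayashi \cite{Ko} asked whether the product of two round spheres of equal radii minimizes $\int|{\rm Weyl}|^2$ on $\S^2\times\S^2$. Gursky \cite{Gu} proved this among metrics of positive Yamabe constant. LeBrun \cite{Le} proved it among metrics carrying a nowhere vanishing self-dual harmonic form, and gave a version for Einstein metrics which are only conformally K\"ahler. The Riemannian De Sitter--Schwarzschild metric is of this last type, with conical singularities. In our setting, LeBrun's hypothesis says that the function $y$ of Lemma \ref{pot} has no critical point. Theorem \ref{ineq} needs neither hypothesis. Its proof also answers Kobayashi's question for static metrics with two spherical horizons (Remark \ref{nariai}).
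\end{remark}

The sum rule is obtained from a determinant whose zeros and poles are the resonances of $P$ and $P_\star$. To bound it, we need resolvent estimates for $P_\star$ in the whole complex plane, and not only in strips. These are proved in the next section. Theorems \ref{sum}, \ref{ineq} and \ref{main} are then proved in Sections \ref{s:sum}, \ref{s:ineq} and \ref{s:main}.

\section{Estimate for the cut-off resolvent.}\label{s:res}

This section only concerns $P_\star$. In the Regge--Wheeler coordinate, $dx=\alpha^{-2}dr$, we have $h_\star=dx^2+V^{-1}|d\omega|^2$. Multiplication by $V^{-1/2}$ conjugates $P_\star$ to an operator on $L^2(dx\,d\omega)$. On the spherical harmonics of degree $\ell$, this operator is
\[
P_\ell=D_x^2+\ell(\ell+1)V+W,\qquad V=\frac{\alpha^2}{r^2},\qquad W=\alpha^2\Big(\frac{\partial_r\alpha^2}{r}+\mu^2\Big).
\]
For $\pm x$ large, $V$ and $W$ are convergent power series in $e^{\mp2\kappa_\pm x}$ without constant term, and the linear coefficient of $V$ is positive.

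For $\im\lambda\gg1$, let $f_\pm\sim e^{\pm i\lambda x}$, $x\to\pm\infty$, be the Jost solutions of $P_\ell f=\lambda^2f$. Let $G_\ell(x,x',\lambda)$ be the kernel of $(P_\ell-\lambda^2)^{-1}$. For a fixed $x_1>0$ we put
\[
\beta_\ell^\pm(\lambda)=\mp\frac{\partial_xf_\pm}{f_\pm}(\pm x_1,\lambda).
\]

\begin{theorem}\sl\label{res}
Let $x_1$ be large enough. The functions $\beta_\ell^\pm$ and $G_\ell$ extend meromorphically to $\lambda\in\C$. There are $c,C>0$ and $\lambda_0\in\C$, independent of $\ell$, with the following properties.

i) We have $G_\ell=\widetilde G_\ell/w_\ell$, where $\widetilde G_\ell(x,x',\lambda)$ and $w_\ell(\lambda)$ are entire in $\lambda$ and, for $|x|,|x'|\leq x_1$,
\[
|w_\ell|+|\widetilde G_\ell|+|\partial_x\widetilde G_\ell|\leq e^{C(\<\ell\>^2+\<\lambda\>^2)},\qquad |w_\ell(\lambda_0)|\geq c\<\ell\>^{-C}.
\]

ii) For $\ell\geq C\<\lambda\>^2$, the $\beta_\ell^\pm$ have no pole and $c\ell\leq\re\beta^\pm_\ell\leq|\beta^\pm_\ell|\leq C\ell$.

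iii) Assume either that $\ell\geq C\<\lambda\>^2$, or that $\lambda=is$ with $|\arg s|\leq\pi/6$ and $|s|\geq C$. Then $\re\beta_\ell^\pm\geq0$, $G_\ell$ has no pole at $\lambda$, and
\begin{equation}\label{agmon}
\|G_\ell(\cdot,\pm x_1,\lambda)\|_{H^1(|x|<x_1-1)}\leq Ce^{-c(\ell+|\lambda|)} .
\end{equation}
\end{theorem}

The two ends are treated in the same way. We give the details at $+\infty$, and write $\kappa=\kappa_+$, $f=f_+$, $\nu=-i\lambda/\kappa$ and $k^2=\ell(\ell+1)$.

\Subsection{Estimate for fixed $\ell$.}

Put $z=e^{-2\kappa x}$ and $k^2V+W=\sum_{j\geq1}v_jz^j$. Then $|v_j|\leq C\<\ell\>^2R^j$, with $R$ independent of $\ell$. We have
\begin{equation}\label{frob}
f=e^{i\lambda x}\sum_{j\geq0}b_jz^j,\qquad b_0=1,\qquad 4\kappa^2j(j+\nu)b_j=\sum_{j'=1}^jv_{j'}b_{j-j'} .
\end{equation}
Suppose that $\nu$ is at distance at least $1/2$ from the negative integers. Then $j|b_j|\leq A\sum_{j'}R^{j'}|b_{j-j'}|$ with $A=C\<\ell\>^2$. By induction, the series $\sum b_jz^j$ is majorized term by term by $(1-Rz)^{-A}$.

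Each $b_j$ has at most simple poles, at negative integer values of $\nu$. By the maximum principle, $\widetilde f=f/\Gamma(1+\nu)$ is therefore entire in $\lambda$. Near $x=x_1$, it is bounded together with its $x$-derivative by $e^{C(\<\ell\>^2+\<\lambda\>^2)}$. Gronwall's lemma extends this bound to $|x|\leq x_1$. We take
\[
\widetilde G_\ell=\widetilde f_-(\min(x,x'))\,\widetilde f_+(\max(x,x')),\qquad w_\ell=\widetilde f_+\partial_x\widetilde f_--\widetilde f_-\partial_x\widetilde f_+ .
\]
This gives the continuations and the upper bounds in {\it i)}.

Let $\lambda_0=is_0$ with $s_0^2=1+\sup|W|$, $s_0>0$. At $\lambda_0$ we have $f''=(k^2V+W+s_0^2)f$, and the coefficient is at least $1$. So $f$ is positive and decreasing. Moreover $f'^2-f^2$ decreases to $0$, whence $-f'\geq f$. The majorant shows that $f\geq e^{-s_0x}/2$ at the point $x>0$ where $z=c\<\ell\>^{-2}$. Hence $f(0)\geq c\<\ell\>^{-C}$. The Wronskian of $f_-$ and $f_+$ is at least $2f_-(0)f_+(0)$, and {\it i)} follows.

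\Subsection{Estimate for $\lambda$ small in comparison to $\ell$.}

Here $\lambda$ may be close to the poles of $f$ on the negative imaginary axis. We avoid any discussion of these poles by going half way around the horizon in the complex domain.

The function $\xi(x)=\int_x^\infty\sqrt V$ is an odd holomorphic function of $e^{-\kappa x}$, with non-zero derivative at the origin. So $\xi$ is a local coordinate, in which $V$ and $W$ are even and holomorphic. We take $x_1$ so large that, with $\xi_1=\xi(x_1)$, this holds near the disc $|\xi|\leq\xi_1$ and $V$ vanishes there only at $\xi=0$. The function $v=V^{1/4}f$ satisfies
\[
\partial_\xi^2v=(k^2+e)v,\qquad e=\frac{W-\lambda^2}{V}+V^{-1/4}\partial_\xi^2V^{1/4},
\]
and $|e|\leq C\<\lambda\>^2$ on $|\xi|=\xi_1$.

Assume that $\nu$ is not a negative integer. By \eqref{frob}, $v$ is $\xi^{\nu+1/2}$ times an even holomorphic function. Thus $\partial_\xi v/v$ is meromorphic and odd, and the function $\sigma=(kv+\partial_\xi v)/(kv-\partial_\xi v)$ satisfies
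\begin{equation}\label{ricc}
\sigma(-\xi)=\frac1{\sigma(\xi)},\qquad \partial_\xi\sigma=2k\sigma+\frac e{2k}(1+\sigma)^2 .
\end{equation}
Suppose that $|\sigma(\xi_1)|\leq2$, and follow the upper half circle from $\xi_1$ to $-\xi_1$. Along it $\re\xi$ decreases. As long as $|\sigma|\leq3$, Duhamel's formula gives
\[
|\sigma(\xi)|\leq2e^{2k(\re\xi-\xi_1)}+8\pi\xi_1k^{-1}\sup|e| .
\]
If $\ell\geq C\<\lambda\>^2$ with $C$ large, the last term is at most $1/4$. So the bound $|\sigma|\leq3$ persists, and $|\sigma(-\xi_1)|<1/2$. This contradicts the first identity in \eqref{ricc}.

We conclude that $|\sigma(\xi_1)|>2$. In other words, at $\xi_1$, the number $\partial_\xi v/(kv)=(\sigma-1)/(\sigma+1)$ lies in the disc with diameter $[1/3,3]$. Since $\beta_\ell^+=\sqrt V\,\partial_\xi v/v+\CO(1)$, we obtain the bounds in {\it ii)}. They extend to the excluded values of $\nu$ because $\beta_\ell^+$ is meromorphic.

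\Subsection{Exponential decay of the kernel.}

Let $Q=k^2V+W-\lambda^2$. In both cases of {\it iii)}, we have $\re Q\geq2c^2(1+\ell+|\lambda|)^2$ on $[-x_1,x_1]$ for some $c>0$. We also have $\re\beta_\ell^\pm\geq0$. In the first case this is {\it ii)}. In the second case $f$ decays at $+\infty$ and $\re Q>0$ on $\R$, so it follows from
\[
-f'(x_1)\overline{f(x_1)}=\int_{x_1}^\infty\big(|f'|^2+Q|f|^2\big)dx .
\]
On $[-x_1,x_1]$, the function $u=G_\ell(\cdot,x',\lambda)$ solves
\[
\int_{-x_1}^{x_1}\big(u'\overline\psi{}'+Qu\overline\psi\big)dx+\sum_\pm\beta_\ell^\pm(u\overline\psi)(\pm x_1)=\overline{\psi(x')},\qquad\psi\in H^1 .
\]
This form is coercive, so $G_\ell$ has no pole. We take $\psi=e^{2\phi}u$ with $\phi=c(\ell+|\lambda|)|x-x'|$. The real part gives
\[
\int_{-x_1}^{x_1}\Big(|(e^\phi u)'|^2+(\re Q-\phi'^2)|e^\phi u|^2\Big)dx\leq|u(x')|\leq C\|e^\phi u\|_{H^1} .
\]
Hence $\|e^\phi u\|_{H^1}\leq C$. For $x'=\pm x_1$ this gives \eqref{agmon}, and Theorem \ref{res} is proved.

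\section{Proof of the sum rule}\label{s:sum}

We use the following facts from Gohberg--Sigal theory (see \cite{GS} and \cite[Appendix C]{DZ}). Let $B(\lambda)$ be a meromorphic family of operators whose polar part at $\lambda_1$ is $\sum_{j\geq1}B_j(\lambda-\lambda_1)^{-j}$, with $B_j$ of finite rank. Its degree $\deg B$ at $\lambda_1$ is the rank of the block matrix $(B_{i+j-1})_{i,j\geq1}$. The degree is invariant under local holomorphic changes of the variable. Assume that, at every point, the constant Laurent coefficient of $B$ is Fredholm of index $0$, and that $B$ is invertible somewhere. Then $B^{-1}$ is a family of the same type, and
\begin{equation}\label{GS}
\ind B:=\frac1{2\pi i}\tr\oint_{\lambda_1}B'B^{-1}d\lambda=\deg B^{-1}-\deg B .
\end{equation}
The index is additive under products. If $B-1$ is of trace class, $\ind B$ is the order of $\det B$ at $\lambda_1$.

\Subsection{Reduction to a compact domain.}\label{s:red}

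Let $x_0$ be such that the perturbation, including that of $U$, is absent from $\{|x|\geq x_0\}$. Fix $x_1>x_0+2$ as in Theorem \ref{res}. Let $\Omega$ be the compact domain of $X$ bounded by $\Sigma=\{x=\pm x_1\}$, and let $\tau:H^1(\Omega)\to H^{1/2}(\Sigma)$ be the trace. Let $\CB(\lambda)$ act on the harmonics of degree $\ell$ on $\{x=\pm x_1\}$ as multiplication by $\beta_\ell^\pm\mp(V'/2V)(\pm x_1)$. We define $A(\lambda):H^1(\Omega)\to H^1(\Omega)^*$ by
\[
\<A(\lambda)\varphi,\psi\>=\int_\Omega\Big(\nabla\varphi\cdot\nabla\overline\psi+\big(\tfrac16\Scal_h+\CV-\lambda^2\big)\varphi\overline\psi\Big)dv_h+\<\CB(\lambda)\tau\varphi,\tau\psi\> .
\]
We define $\Omega_\star$ and $A_\star$ in the same way for $P_\star$, with the same $\CB$.

By Theorem \ref{res} {\it ii)}, on any disc, $\CB:H^{1/2}\to H^{-1/2}$ is the sum of a meromorphic family of finite rank and a holomorphic family with non-negative real part. So $A$ is a Fredholm family as above. By {\it iii)}, $A(is)$ is coercive for large $s>0$. For $\im\lambda\gg1$, an $L^2$ solution of $(P-\lambda^2)\varphi=0$ in the ends satisfies $\partial_n\varphi+\CB\tau\varphi=0$ on $\Sigma$, where $n$ is the outer normal of $\Omega$. Hence
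\[
1_\Omega(P-\lambda^2)^{-1}1_\Omega=A(\lambda)^{-1}\quad\text{on }L^2(\Omega).
\]
As $x_1$ can be arbitrarily large, this gives the meromorphic continuation of the resolvent.

\begin{lemma}\sl\label{mult}
At every $\lambda_1\in\C$ we have $\deg A^{-1}=m(\lambda_1)$.
\end{lemma}

\begin{proof}
Let $\lambda_1\neq0$, and write the polar part of the resolvent as $\sum_{j=1}^JB_j(\lambda^2-\lambda_1^2)^{-j}$. On $C_0^\infty$ we have $B_{j+1}=(P-\lambda_1^2)B_j=B_j(P-\lambda_1^2)$. So $P-\lambda_1^2$ acts on the range $\mathcal F$ of $B_1$ as a nilpotent map $\mathcal N$, and $B_j=\mathcal N^{j-1}B_1$. The block matrix $(\mathcal N^{i-1}\mathcal N^{j-1}B_1)$ thus has rank $\dim\mathcal F$. The residue in the variable $\lambda$ is $B_1$ composed with an invertible polynomial in $\mathcal N$, so it has the same rank.

The elements of $\mathcal F$ solve $(P-\lambda_1^2)^J\varphi=0$. By unique continuation they are determined by their restrictions to $\Omega$. Since the kernel of $B_1$ is symmetric, cutting off to $\Omega$ changes none of these ranks. Finally, $L^2(\Omega)$ is dense in $H^1(\Omega)^*$, so we have computed $\deg A^{-1}$.

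It remains to consider $\lambda_1=0$. No non-zero solution of $P_\ell f=0$ is square integrable near $\pm\infty$. By unique continuation, $0$ is not an eigenvalue of $P$. The spectral theorem then gives $\lambda^2(P-\lambda^2)^{-1}\to0$ strongly as $\lambda\to0$ with $\arg\lambda=\pi/4$. So the pole at $0$ is at most simple, and the same argument applies to its residue.
\end{proof}

\Subsection{The relative determinant.}

We follow the gluing idea of Burghelea--Friedlander--Kappeler \cite{BFK}. Let $P^D$ be the Dirichlet realization of $P$ on $\Omega$, with eigenvalues $e_j$, and put $R^D(\lambda)=(P^D-\lambda^2)^{-1}$. Let $\CD(\lambda)$ be the Dirichlet-to-Neumann map of $P-\lambda^2$ on $\Omega$. Weyl's law gives $\#\{e_j\leq r^2\}=\CO(r^3)$. So, for a fixed large $z_0$, the product
\[
F(\lambda)=\prod_j\Big(1-\frac{\lambda^2+z_0}{e_j+z_0}\Big)\exp\Big(\frac{\lambda^2+z_0}{e_j+z_0}\Big)
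\]
is entire of finite order. We define $\CD_\star$ and $F_\star$ in the same way, and set
\[
1+K=(\CD+\CB)(\CD_\star+\CB)^{-1}\quad\text{on }H^{-1/2}(\Sigma).
\]

Let $\chi=\chi(x)$ be supported in $|x|>x_0$ and equal to $1$ near $\{|x|\geq x_1-1\}$. Suppose that $\varphi_\star$ solves $(P_\star-\lambda^2)\varphi_\star=0$ in $\Omega_\star$. Then $\chi\varphi_\star-R^D[P,\chi]\varphi_\star$ solves $(P-\lambda^2)\varphi=0$ in $\Omega$, with the same boundary values. The solution with boundary values $(\CD_\star+\CB)^{-1}\psi$ is $A_\star^{-1}\tau^*\psi$. Therefore
\begin{equation}\label{K}
K(\lambda)=-\partial_nR^D(\lambda)\,[P,\chi]\,A_\star(\lambda)^{-1}\tau^* .
\end{equation}
Let $\Pi_\ell$ be the projector on the harmonics of degree $\ell$ on $\Sigma$, whose rank is $2(2\ell+1)$. By \eqref{K} and elliptic regularity,
\begin{equation}\label{Kl}
\|K\Pi_\ell\|\leq C\<\ell\>\,\vartheta(\lambda)\max_\pm\|G_\ell(\cdot,\pm x_1,\lambda)\|_{H^1(|x|<x_1-1)},\qquad\vartheta=\<\lambda\>^2\big(1+\|R^D\|\big).
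\end{equation}
By \eqref{agmon}, $K$ is a meromorphic family of trace class operators, with polar parts of finite rank. We can now define
\[
D(\lambda)=\frac{F(\lambda)}{F_\star(\lambda)}\det\big(1+K(\lambda)\big).
\]

\begin{proposition}\sl\label{det}
The function $D$ is meromorphic of finite order. Its order of vanishing at any $\lambda$ is $m(\lambda)-m_\star(\lambda)$. The counting functions of $m$ and $m_\star$ grow at most polynomially.
\end{proposition}

\begin{proof}
Split $H^1(\Omega)$ into $H_0^1(\Omega)$ and a complement, which $\tau$ identifies with $H^{1/2}(\Sigma)$. Then $A$ is the product of ${\rm diag}(P^D-\lambda^2,\CD+\CB)$ and two unipotent triangular families, whose index is $0$. Hence
\[
\ind A=\ind(P^D-\lambda^2)+\ind(\CD+\CB),
\]
and the order of $D$ is $\ind A-\ind A_\star$. The poles of $A$ and of $A_\star$ come only from $\tau^*\CB\tau$, and $\tau$ is onto. So $\deg A=\deg\CB=\deg A_\star$. By \eqref{GS} and Lemma \ref{mult}, the order of $D$ is $m-m_\star$.

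We next work in the disc $|\lambda-\lambda_0|\leq r$, with $r$ large. By Theorem \ref{res} {\it iii)}, only the harmonics $\ell\leq Cr^2$ contribute to $m_\star$. By {\it i)} and Jensen's formula, $w_\ell$ has $\CO(\ell^2+r^2)$ zeros in this disc. At a zero of order $J$, the range of the residue of $G_\ell$ consists of solutions of $(P_\ell-\lambda^2)^Jf=0$, so its dimension is at most $2J$. Thus the resonances of $P_\star$, and with them the poles of $D$, have a polynomially bounded counting function.

It remains to bound the mean of $\log^+|D|$ over the circle $|\lambda-\lambda_0|=r$. The factor $F/F_\star$ has finite order. We use $|\det(1+K)|\leq\det(1+|K|)$ and the inequality $\det(1+|K_1+K_2|)\leq\det(1+|K_1|)\det(1+|K_2|)$ of Seiler--Simon \cite{SS}. They give
\[
\log|\det(1+K)|\leq\sum_\ell2(2\ell+1)\log\big(1+\|K\Pi_\ell\|\big).
\]
By \eqref{Kl} and \eqref{agmon}, the terms with $\ell\geq Cr^2$ contribute at most $C(\log 2\vartheta)^3$. By \eqref{Kl} and {\it i)}, the remaining terms satisfy
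\[
\log\big(1+\|K\Pi_\ell\|\big)\leq C(\ell^2+r^2)+\log\vartheta+\log^+|w_\ell|^{-1}.
\]
The mean of $\log^+|w_\ell|^{-1}$ is $\CO(\ell^2+r^2)$, again by Jensen's formula. The mean of $(\log^+|\lambda^2-e_j|^{-1})^3$ is bounded uniformly in $j$ and $r$, and it vanishes except for $\CO(r^3)$ values of $j$. So the mean of $(\log2\vartheta)^3$ is $\CO(r^3)$.

Altogether, the Nevanlinna characteristic of $D$ is $\CO(r^C)$. Hence $D$ has finite order and polynomially many zeros. This also bounds the counting function of $m$.
\end{proof}

\Subsection{Asymptotics in the upper half plane.}

Let $\lambda=is$, with $|\arg s|\leq\pi/6$ and $|s|\to\infty$. By \eqref{Kl} and \eqref{agmon}, the trace norm of $K$ is $\CO(e^{-c|s|})$. So only $F/F_\star$ contributes to the expansion of $\log D$.

The Dirichlet heat traces have expansions as $t\to0$, whose coefficients are integrals of local invariants over the domain and its boundary \cite{Gi}. Since $P$ and $P_\star$ agree near $\Sigma$, the boundary terms cancel in the difference, and
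\[
\tr e^{-tP^D}-\tr e^{-tP_\star^D}\sim(4\pi t)^{-3/2}\sum_{j\geq0}a_jt^j .
\]
Up to a divergence, whose contribution also cancels, the interior invariant of order $j=2$ for the operator \eqref{P} is
\[
\frac1{180}\big(|{\rm Riem}_h|^2-|\Ric_h|^2\big)+\frac12\CV^2 .
\]
In dimension three, $|{\rm Riem}|^2=4|\Ric|^2-\Scal^2$. So the first bracket equals $3|E|^2$, and
\[
a_2=\CI-\CI_\star .
\]

With $z=s^2$ we have $\partial_z^2\log F=-\int_0^\infty te^{-tz}\tr e^{-tP^D}dt$. We apply Watson's lemma and integrate twice in $z$. This gives
\begin{equation}\label{logD}
\log D(is)\sim c'+c''s^2-(4\pi)^{-3/2}\sum_{j\geq0}\Gamma\big(j-\tfrac32\big)a_js^{3-2j}.
\end{equation}
The term $j=2$ is $-a_2/(8\pi s)$. As \eqref{logD} holds in a sector, it can be differentiated. On the other hand, Proposition \ref{det} and Hadamard's factorization theorem give, for $n$ large,
\[
\partial_s^n\log D(is)=(-1)^{n-1}(n-1)!\sum_\lambda\frac{m(\lambda)-m_\star(\lambda)}{(s+i\lambda)^n}.
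\]
Comparing the two formulas proves Theorem \ref{sum}.

\section{Proof of the inequality for the Weyl tensor}\label{s:ineq}

We write $|E|^2$ as a sum of two squares and a divergence, in the spirit of Robinson's proof \cite{Ro} of the uniqueness of the Schwarzschild metric. Since no field equation is available, the identity is built on an electrostatic potential rather than on $N$. Unless otherwise stated, norms and derivatives refer to $h$.

In the variable $y=1/r$, the model metric is
\begin{equation}\label{model}
h_\star=\frac{dy^2}{\Theta(y)^2}+\frac{|d\omega|^2}{\Theta(y)},\qquad\Theta(y)=y^2-2My^3-\frac\Lambda3,\qquad y_+<y<y_- ,
\end{equation}
where $y_\pm=1/r_\pm$. We have $\Theta(y_\pm)=0$ and $\Theta'(y_\pm)=\pm2\kappa_\pm$. The function $y$ is harmonic for $h_\star$, and $|\nabla y|=\Theta$.

\Subsection{The electrostatic potential.}

\begin{lemma}\sl\label{pot}
There is a function $y$ on $X$ with $\Delta_hy=0$ and $y_+<y<y_-$, which has the following property. Near the horizon of surface gravity $\kappa_\pm$, we have $y=y_\pm+\rho^2w$, where $w$ is a smooth function of $(\rho^2,\omega)$ which does not vanish.
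\end{lemma}

\begin{proof}
The equation reads $\dive_\gamma(N^{-1}\nabla^\gamma y)=0$. We look for $y=y_0+N^2v$, where $y_0$ is smooth and equal to $y_\pm$ near the two horizons. We must solve
\[
\mathcal Lv:=\Delta_\gamma v+3N^{-1}\nabla^\gamma N\cdot\nabla^\gamma v+2N^{-1}(\Delta_\gamma N)v=-N^{-1}\dive_\gamma(N^{-1}\nabla^\gamma y_0),
\]
and the right hand side is in $C_0^\infty(X)$.

Let $\widetilde N>0$ be smooth on $X$ and equal to $N/\kappa_\pm$ near the horizons. Collapse the spheres $\S^3$ over the boundary in $\overline X\times\S^3$. By the regularity assumption, $\gamma+\widetilde N^2g_{\S^3}$ is a smooth metric on the resulting closed $6$-manifold. The smooth $SO(4)$-invariant functions there are the smooth functions on $X$ which are smooth in $(\rho^2,\omega)$ at the horizons. On these functions, $\mathcal L$ is the Laplacian plus smooth invariant terms of lower order, and it is symmetric with respect to $N^3dv_\gamma$.

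If $\mathcal Lv=0$, then $N^2v$ is $h$-harmonic and vanishes on the boundary, so $v=0$ by the maximum principle. Hence $\mathcal L$ is invertible on invariant functions, and $y$ exists. The maximum principle gives $y_+<y<y_-$ in $X$. Near a horizon, $v$ thus has a constant sign and solves $\mathcal Lv=0$. The horizon consists of interior points of the $6$-manifold, so $v\neq0$ there by the strong maximum principle.
\end{proof}

The function $y$ may have critical points, and its level sets may have any topology. The identity below is not affected by this.

\Subsection{A divergence identity.}

We first choose some functions of $y\in[y_+,y_-]$. Put
\[
\delta=\frac{M(y_-^2-y_+^2)}{\kappa_-+\kappa_+},\qquad p(y)=p_0-2My^2,\qquad p_0=2\delta\kappa_++2My_+^2>0 .
\]
Then
\begin{equation}\label{p}
3p'=\Theta''-2,\qquad p(y_\pm)=\delta\,\Theta'(y_\pm).
\end{equation}
We claim that $0<\delta<1$. Indeed $\kappa_-+\kappa_+=3M(y_-^2-y_+^2)-(y_--y_+)$, so $\delta<1$ is equivalent to $2M(y_-+y_+)>1$. This follows from $\Theta(y_-)=\Theta(y_+)$, which reads $2M(y_-^2+y_-y_++y_+^2)=y_-+y_+$.

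Next we set
\begin{gather*}
J=p\Theta'-p'\Theta,\qquad Z=J\Theta'+\Theta(2p-p''\Theta),\\
a=\frac p\Theta,\qquad b=\frac{J-p^2}{\Theta^2},\qquad c=\frac Z{2\Theta^3}.
\end{gather*}
Note that $a'=-J/\Theta^2$ and $b=-a'-a^2$. In $J-p^2$ the terms of degree $3$ and $4$ cancel:
\[
J-p^2=-2Mp_0\,y^2+\big(2p_0-\tfrac43M\Lambda\big)y-p_0^2 .
\]
This polynomial is concave. By \eqref{p}, it equals $\delta(1-\delta)\Theta'(y_\pm)^2>0$ at $y_\pm$. Therefore
\begin{equation}\label{b}
b>0\quad\text{on }]y_+,y_-[ .
\end{equation}

We shall also need the relations
\begin{equation}\label{c}
2c=b'-aa'+3b\frac{\Theta'}\Theta,\qquad c'=-\frac32\Big(a'^2+b\frac{\Theta'^2}{\Theta^2}\Big).
\end{equation}
For the first one, the right hand side multiplied by $\Theta^3$ is
\[
(J'-2pp')\Theta+(J-p^2)\Theta'+pJ=J\Theta'+\Theta(J'-3pp').
\]
This equals $Z$, because $J'=p\Theta''-p''\Theta$ and $\Theta''=3p'+2$. The second one is equivalent to
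\[
\Theta Z'=3Z\Theta'-3J^2-3(J-p^2)\Theta'^2 .
\]
Using $p'''=0$ and $\Theta''=3p'+2$, one finds that both sides equal
\[
\Theta\big(6pp'\Theta'+6p\Theta'-3p'^2\Theta-3p''\Theta\Theta'\big).
\]

We now compose these functions with the potential $y$ of Lemma \ref{pot}. Let
\[
q=|\nabla y|,\qquad H=\nabla^2y,\qquad T=dy\otimes dy-\tfrac13q^2h,\qquad\mathsf G=\Ric_h-\tfrac12\Scal_hh .
\]
The tensors $H$ and $T$ are trace-free, $|T|^2=\frac23q^4$, and $\dive\mathsf G=0$.

\begin{proposition}\sl\label{identity}
On all of $X$ we have
\begin{equation}\label{id}
|E|^2=\Big|E-aH-\frac32a'T\Big|^2+b\,\Big|H-\frac{3\Theta'}{2\Theta}T\Big|^2+\dive Y,
\end{equation}
where $Y=2a\,\mathsf G\nabla y+a'H\nabla y+cq^2\nabla y$.
\end{proposition}

\begin{proof}
Let $\Xi=aH+\frac32a'T$. We have $\dive(a\mathsf G\nabla y)=a\,E\cdot H+a'\mathsf G(\nabla y,\nabla y)$ and $3E-2\mathsf G=\Ric_h$. Hence
\[
2E\cdot\Xi=\dive(2a\mathsf G\nabla y)+a'\Ric_h(\nabla y,\nabla y).
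\]
Bochner's formula $\Ric_h(\nabla y,\nabla y)=\dive(H\nabla y)-|H|^2$ gives
\[
a'\Ric_h(\nabla y,\nabla y)=\dive(a'H\nabla y)-a'|H|^2-a''H(\nabla y,\nabla y).
\]
Moreover $|\Xi|^2=a^2|H|^2+3aa'H(\nabla y,\nabla y)+\frac32a'^2q^4$. We insert these formulas in $|E|^2=|E-\Xi|^2+2E\cdot\Xi-|\Xi|^2$ and use $b=-a'-a^2$. We get
\[
|E|^2=|E-\Xi|^2+\dive(2a\mathsf G\nabla y+a'H\nabla y)+b|H|^2+(b'-aa')H(\nabla y,\nabla y)-\frac32a'^2q^4 .
\]
Finally,
\[
b|H|^2=b\Big|H-\frac{3\Theta'}{2\Theta}T\Big|^2+3b\frac{\Theta'}\Theta H(\nabla y,\nabla y)-\frac32b\frac{\Theta'^2}{\Theta^2}q^4 .
\]
By \eqref{c}, the terms left over add up to $2cH(\nabla y,\nabla y)+c'q^4=\dive(cq^2\nabla y)$.
\end{proof}

\Subsection{The contribution of the horizons.}

For $t$ close to $y_\pm$, the level set $\Sigma_t=\{y=t\}$ is a smooth sphere close to the corresponding horizon. Let $n=\nabla y/q$ be its normal, $dA$ its area element, $K_t$ its Gauss curvature and $\mathring{\rm II}$ its trace-free second fundamental form. Since $y$ is harmonic, the flux $\Phi=\int_{\Sigma_t}q\,dA$ does not depend on $t$, and it is the same at both ends.

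\begin{lemma}\sl\label{flux}
We have
\[
\lim_{t\to y_\pm}\int_{\Sigma_t}Y\cdot n\,dA=-8\pi p(y_\pm)+\Phi\,(p_0-2M\Lambda).
\]
\end{lemma}

\begin{proof}
Put $\theta=q/\Theta$ and $\partial_y=q^{-2}\nabla y$. By Lemma \ref{pot}, $\Theta$ is comparable to $\rho^2$ near the horizon, and we have the following three facts.

First, $q=N|\nabla^\gamma y|_\gamma$ and $\Theta(y)$ are both of the form $2\kappa_\pm|w|\rho^2$ times a smooth function of $(\rho^2,\omega)$ equal to $1$ at $\rho=0$. The vector field $\partial_y$ is smooth in these variables as well. So $\theta=1+\CO(\Theta)$ and $\zeta:=\Theta\,\partial_y\theta=\CO(\Theta)$.

Second, $\Sigma_t$ is a level set of the smooth defining function $\rho\sqrt{|w|}$, and the horizon is totally geodesic for $\gamma$. So the second fundamental form of $\Sigma_t$ for $\gamma$ is $\CO(\rho)$. By conformal covariance, $|\mathring{\rm II}|_h=\CO(\rho^2)=\CO(\Theta)$.

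Third, the rescaled metrics $|t-y_\pm|\,h|_{\Sigma_t}$ converge smoothly as $t\to y_\pm$. So $\int|K_t|\,dA$ is bounded.

Let $\eta=H(n,n)/q=\partial_yq=\Theta'\theta+\zeta$. As $H$ is trace-free, the mean curvature of $\Sigma_t$ is $-\eta$. The Gauss equation gives $\mathsf G(n,n)=\frac14\eta^2-\frac12|\mathring{\rm II}|^2-K_t$. Therefore
\begin{align*}
Y\cdot n&=-2p\theta K_t+\frac q\Theta\Big(\frac p2\eta^2-J\theta\eta+\frac Z2\theta^2-p|\mathring{\rm II}|^2\Big)\\
&=-2p\theta K_t+q\Big(\big(p+\tfrac12p'\Theta'-\tfrac12p''\Theta\big)\theta^2+p'\theta\zeta+\frac{p\zeta^2}{2\Theta}-\frac{p|\mathring{\rm II}|^2}\Theta\Big)\\
&=-2p\theta K_t+q\big(p+\tfrac12p'\Theta'+\CO(\Theta)\big).
\end{align*}
By the Gauss--Bonnet theorem, $\int\theta K_t\,dA\to4\pi$. To conclude, we note that $p+\frac12p'\Theta'=p_0-2M\Lambda-6M\Theta$.
\end{proof}

We integrate \eqref{id} over $\{t_+<y<t_-\}$ and let $t_\pm\to y_\pm$. The unknown flux $\Phi$ cancels between the two horizons, and $8\pi(p(y_+)-p(y_-))=16\pi M(y_-^2-y_+^2)$. We obtain
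\begin{equation}\label{deficit}
\int_X|E|^2dv_h=16\pi M(y_-^2-y_+^2)+\int_X\Big(\Big|E-aH-\frac32a'T\Big|^2+b\Big|H-\frac{3\Theta'}{2\Theta}T\Big|^2\Big)dv_h .
\end{equation}
By \eqref{b}, the last integral is non-negative.

\Subsection{The case of equality.}\label{s:eq}

Consider first a metric
\begin{equation}\label{warp}
h=\Theta^{-2}dy^2+\Theta^{-1}h_0 ,
\end{equation}
where $h_0$ is a metric on $\S^2$ with Gauss curvature $K_0$. A direct computation gives $q=\Theta$ and $H=\frac{3\Theta'}{2\Theta}T$, as well as
\begin{equation}\label{Enn}
E=\frac{\Theta''-2K_0}{2\Theta}\,T,\qquad aH+\frac32a'T=\frac{3p'}{2\Theta}\,T=\frac{\Theta''-2}{2\Theta}\,T .
\end{equation}
So both squares in \eqref{deficit} vanish exactly when $K_0=1$. In particular they vanish for $h_\star$, and \eqref{W} is proved.

Conversely, assume equality in \eqref{W}. Then $H=\frac{3\Theta'}{2\Theta}T$, which implies $\nabla q^2=2H\nabla y=2q^2\nabla\log\Theta$. So $q/\Theta$ is constant, and it equals $1$ by its behavior at the horizons. Hence $y$ has no critical point, and the flow of $\partial_y$ identifies $X$ with $]y_+,y_-[\,\times\S^2$.

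The second fundamental form of the level sets is $q^{-1}H=-\frac12\Theta'h$. So the induced metrics $h_y$ satisfy $\Theta\,\partial_yh_y=-\Theta'h_y$, and $h$ has the form \eqref{warp}. By \eqref{Enn}, $K_0=1$. Thus $h$ is isometric to $h_\star$, by a map which sends $y$ to $1/r$. This ends the proof of Theorem \ref{ineq}.

\begin{remark}\rm\label{nariai}
The proof also applies to two equal surface gravities $\kappa$, with $\Theta=\kappa^2-y^2$ and $p=-4y/3$. Indeed \eqref{p} holds with $\delta=2/3$, we have $J-p^2=\frac43\kappa^2-\frac49y^2>0$, and $p+\frac12p'\Theta'=0$. The result is $\int|E|^2dv_h\geq64\pi\kappa/3$. In this case $N^2dt^2+\gamma$, with $t$ of period $2\pi/\kappa$, extends smoothly to a closed $4$-manifold. By \eqref{weyl}, it satisfies
\[
\int|{\rm Weyl}|^2\geq\frac{256\pi^2}3,
\]
with equality only if it is conformal to the product of two unit spheres.
\end{remark}

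\section{Proof of the main theorem}\label{s:main}

\Subsection{Equality of the invariants.}

By assumption, $d=m-m_\star$ has finite support. The left hand side of \eqref{sumrule} is then a rational function of $s$. Its coefficient of $s^{-n-j}$ at infinity is a non-zero multiple of $\sum d(\lambda)\lambda^j$. Only odd $j$ occur on the right hand side. So $\sum d(\lambda)\lambda^{2j}=0$ for all $j\geq0$, which means that $d(\lambda)+d(-\lambda)=0$ for all $\lambda$.

Now $d=0$ in $\im\lambda>0$, and hence also in $\im\lambda<0$. Since $P$ and $P_\star$ have real coefficients, $d(-\overline\lambda)=d(\lambda)$, and so $d=0$ on $\R$ as well. Thus $d$ vanishes identically, and Theorem \ref{sum} gives
\begin{equation}\label{equal}
\CI=\CI_\star .
\end{equation}

\Subsection{The conformal mass.}

Let $\mu^2=2\Lambda/3$. Then $\CV_\star=0$, and \eqref{equal} reads
\[
\frac1{60}\Big(\int_X|E|^2dv_h-\int_{X_\star}|E_\star|^2dv_{h_\star}\Big)+\frac12\int_X\CV^2dv_h=0 .
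\]
By Theorem \ref{ineq}, both terms are non-negative, so both vanish. Hence $U=S/6$, and there is an isometry $\Psi:(X,h)\to(X_\star,h_\star)$. Since $g=N^2(dt^2-h)$, the metric $g$ is conformal to $g_\star$. If $U$ is constant, then $S=4\Lambda$, and part $(i)$ follows from the next lemma.

\begin{lemma}\sl\label{lapse}
Let $g$ be a localized perturbation of $g_\star$ with $S=4\Lambda$, for which equality holds in \eqref{W}. Then $g$ is isometric to $g_\star$.
\end{lemma}

\begin{proof}
The isometry $\Psi$ of Section \ref{s:eq} sends each end of $X$ to the corresponding end of $X_\star$. By \eqref{Enn}, $|E_\star|^2=24M^2y^2\Theta(y)^2$ with $y=1/r$. This function is strictly monotone in $r$ near each horizon. As $h=h_\star$ in the ends, $\Psi$ preserves $r$ near the horizons. So $N=\alpha\circ\Psi$ there.

Since $S=S_\star=4\Lambda$, both $N$ and $\alpha\circ\Psi$ solve the conformal equation
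\[
\Big(-\Delta_h+\frac16\Scal_h\Big)u=\frac{2\Lambda}3u^3 .
\]
Their difference solves a linear elliptic equation with smooth coefficients and vanishes on an open set. By unique continuation it vanishes on $X$. Thus $N=\Psi^*\alpha$ and $\gamma=N^2h=\Psi^*\gamma_\star$.
\end{proof}

For $U=\mu^2$ constant, $\CI-\CI_\star$ is a polynomial of degree at most two in $\mu^2$. If it vanishes for three masses, it vanishes for the conformal mass. This proves the assertion on three masses made after Theorem \ref{main}.

\Subsection{The massless wave equation.}

Let $U=0$, so that $\CV^2dv_h=\frac1{36}S^2N\,dv_\gamma$. For a curvature quantity $f$, we write $[f]=\int_\Omega fN\,dv_\gamma-\int_{\Omega_\star}f_\star N_\star\,dv_{\gamma_\star}$. Let $\mathring\Ric$ be the trace-free Ricci tensor of $N^2dt^2+\gamma$.

We apply the Chern--Gauss--Bonnet formula on $\S^1\times\Omega$ and on $\S^1\times\Omega_\star$. Both Euler characteristics vanish, and the boundary terms are the same. Hence
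\[
\big[\,|{\rm Weyl}|^2-2|\mathring\Ric|^2+\tfrac16S^2\big]=0 .
\]
Together with \eqref{weyl} and \eqref{I}, this gives
\begin{equation}\label{massless}
\CI-\CI_\star=\frac1{120}\big[\,|{\rm Weyl}|^2\big]+\frac1{72}[S^2]=\frac1{60}\big[\,|\mathring\Ric|^2\big]+\frac1{80}[S^2].
\end{equation}
We write $S^2=(S-4\Lambda)^2+8\Lambda(S-2\Lambda)$ and $(S-2\Lambda)N=(\Scal_\gamma-2\Lambda)N-2\Delta_\gamma N$. The integral of $\Delta_\gamma N$ is a boundary term, which is the same for both metrics. Since $\Scal_{\gamma_\star}=2\Lambda$, we get $[S-2\Lambda]=16\pi\CE$. As $g_\star$ is an Einstein metric, it follows that
\[
\CI-\CI_\star=\int_X\Big(\frac1{60}|\mathring\Ric|^2+\frac1{80}(S-4\Lambda)^2\Big)N\,dv_\gamma+\frac{8\pi\Lambda}5\,\CE .
\]
If $\CE\geq0$, then \eqref{equal} forces $S=4\Lambda$ and $\CE=0$. In particular $[S^2]=0$. The first equality in \eqref{massless} then shows that equality holds in \eqref{W}. By Lemma \ref{lapse}, $g$ is isometric to $g_\star$. This proves part $(ii)$, and the proof of Theorem \ref{main} is complete.

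\end{document}
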